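\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{a4wide}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{theostar}{Theorem}
\renewcommand{\thetheostar}{\Alph{theostar}}
\theoremstyle{remark}
\newtheorem{bmrk}[lem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\so}{\mathcal{O}}
\newcommand{\Hol}{\mathcal{H}}
\newcommand{\BW}{\mathcal{D}}
\newcommand{\aL}{\mathfrak{a}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Symm}{\operatorname{Symm}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\covol}{\operatorname{covol}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Imag}{\operatorname{Im}}
\newcommand{\detp}{\operatorname{det}'}
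\newcommand{\tors}{\mathrm{tors}}
\newcommand{\bs}{\backslash}

\title[Torsion in symmetric powers without analytic torsion]{The growth of torsion in symmetric powers on Bianchi groups, without analytic torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of the theorem of J. Pfaff and J. Raimbault on the exponential growth of torsion in the cohomology of a congruence subgroup $\Gamma$ of a Bianchi group with coefficients in the $m$-th symmetric power. The proof also gives the exact rate: the logarithm of the order of the torsion in degree two is asymptotic to $m^2\vol(\Gamma\bs\HH^3)/2\pi$. We work directly with the Voronoi complex, and use no analytic torsion, trace formula or Cheeger--M\"uller theorem.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Arithmetic hyperbolic $3$-manifolds tend to have a large amount of torsion in their cohomology. For closed manifolds, Nicolas Bergeron and Akshay Venkatesh \cite{BV} proved this along towers of coverings with suitable coefficients, and Simon Marshall and Werner M\"uller \cite{MaM} proved it for a fixed manifold and growing symmetric powers. Jonathan Pfaff and Jean Raimbault \cite{PR} carried the second result over to congruence subgroups of Bianchi groups, with two bounds in place of a limit. The purpose of this paper is to prove their theorem by classical means.

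We begin with some notation. Let $F=\Q(\sqrt{-D})$ be an imaginary quadratic field, $\so$ its ring of integers and $\Gamma_D:=\SL_2(\so)$. We write $\Gamma(\aL)$ for the principal congruence subgroup of level $\aL$ and put $X_\aL:=\Gamma(\aL)\bs\HH^3$. A subgroup of $\Gamma_D$ is neat if each of its elements which has a root of unity as an eigenvalue is unipotent. Such a group is torsion-free and its cusp stabilizers are unipotent. The group $\Gamma_D$ preserves the lattice $\Lambda(m):=\Symm^m\so^2$ in $V(m):=\Symm^m\C^2$. We shall prove the following.

\begin{theostar}\label{Main}
Let $\Gamma$ be a neat congruence subgroup of $\Gamma_D$ and let $X:=\Gamma\bs\HH^3$. Then
\begin{equation}\label{mainH2}
\lim_{m\to\infty}\frac{\log|H^2(\Gamma;\Lambda(m))_{\tors}|}{m^2}=\frac{\vol(X)}{2\pi}
\end{equation}
and, as $m\to\infty$,
\begin{equation}\label{mainH1}
\log|H^1(\Gamma;\Lambda(m))_{\tors}|=O(m\log m).
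\end{equation}
\end{theostar}

The main theorem of \cite{PR} asserts that there are $C_1,C_2>0$, depending only on $\Gamma_D$, such that for $\Gamma=\Gamma(\aL)$ with $N(\aL)>C_1$ the estimate \eqref{mainH1} holds\footnote{The logarithm is missing from the statement in the arXiv version of \cite{PR}, but \eqref{mainH1} is what is proved there. It cannot be dropped, since the group contains $\aL^{-1}\Lambda(m)/\Lambda(m)$.} and the lower and upper limits of the quotient in \eqref{mainH2} lie between
\begin{equation}\label{PRbounds}
\frac{\vol(X_\aL)}{2\pi}\left(1-\frac{C_1}{N(\aL)}\right)\qquad\text{and}\qquad\frac{\vol(X_\aL)}{\pi}\left(1+\frac{C_2}{N(\aL)}\right).
\end{equation}
Theorem \ref{Main} gives this for every $D$ with $C_1=4$ and any $C_2>0$. Indeed, if the eigenvalues of $\gamma\in\Gamma(\aL)$ are roots of unity, then $\det(\gamma-1)$ is an element of $\aL^2$ of norm at most $16$; so $\Gamma(\aL)$ is neat when $N(\aL)>4$.

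The proof in \cite{PR} combines the asymptotics of the regularized analytic torsion, obtained from the Selberg trace formula \cite{MP}, with a gluing formula \cite{Pf}, adelic intertwining operators and Damerell's work on $L$-values. The closest later work that we know of is due to M\"uller and Fr\'ed\'eric Rochon \cite{MR2}. They state the bounds $\vol(X)/2\pi$ and $\vol(X)/\pi$, for non-congruence subgroups as well, and leave the existence of the limit open. Their argument dispenses with the intertwining operators, but rests on the same asymptotics and on their Cheeger--M\"uller theorem for manifolds with cusps \cite{MR1}. The growth of the Reidemeister torsion alone was found by M\"uller \cite{Mu} for closed manifolds and by Pere Menal-Ferrer and Joan Porti \cite{MFP} in the presence of cusps, again by way of analytic torsion. Their constant is $1/4\pi$ because they take determinants over $\C$, while ours are over $\R$. We use none of these results.

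Let us describe our method. The Voronoi tessellation of $\HH^3$ gives a complex with three terms, made of one copy of $V(m)$ for each cell. After a choice of norms, the order of the torsion is a product of covolumes, determinants and regulators. The main idea is to let the norm depend on the cell. Each cusp $a$ defines a linear form $\ell_a$ on $\C^2$, and on the cell $\sigma$ we measure a polynomial by its supremum on
\[
K_\sigma:=\{w\in\C^2\colon |\ell_a(w)|<1\text{ for every vertex $a$ of }\sigma\}.
\]
The covolumes are then Vandermonde determinants. Their growth is given by dilogarithms, which add up to the volume of $X$. Moreover, the sum of the complexes over all $m$ behaves like the \v Cech complex of a covering of $\C^2$ by convex sets, and Cartan's Theorem B shows that the determinants are negligible. These two steps replace all of the spectral theory.

There remain the regulators. In \cite{PR} and \cite{MR2} one of them is estimated in terms of the torsion itself, at the cost of a factor $2$. Starting from our formula this would only give the lower bound $\vol(X)/4\pi$, which is weaker than \eqref{PRbounds}. We show instead that the regulators are negligible, by writing down enough cocycles of small height in terms of elliptic functions.

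Several ingredients have well-known ancestors. The covolume computation is a case of the relation between transfinite diameter, energy and volumes of unit balls (see \cite{DeM}, \cite{BB}), and the dilogarithm enters as in the Cassaigne--Maillot formula for the Mahler measure of a linear form \cite{Mai}. The comparison of a covering with a dilated one goes back to Cartan and Serre \cite{CS}. The cocycles are not new: they are smoothed versions of those of Sczech \cite{Sc}, related to those in \cite{BCG} and \cite{KS}, and our construction by residues is modelled on \cite{SV} and \cite{LSSW}. Branchereau \cite{Br} used Sczech's cocycle to bound denominators of Eisenstein classes, and Du \cite{Du} computed the constant terms of the classes of \cite{KS}. We prove all that we need from this circle of ideas. Apart from textbook homological algebra and elliptic functions, we quote four classical facts, each stated where it is used: the existence of the Voronoi tessellation, the volume of an ideal tetrahedron, Theorem B for convex sets, and the algebraicity of $j(\so)$.

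\medskip

Section \ref{voronoi} sets up the complex and proves \eqref{mainH1}. The covolumes are computed in section \ref{covolumes} and the determinants are estimated in section \ref{determinants}. In section \ref{cocycles} we construct the cocycles, and in section \ref{regulators} we bound the regulators and deduce \eqref{mainH2}.

\section{Torsion in cohomology and the Voronoi complex}\label{voronoi}

We fix $\Gamma$ as in Theorem \ref{Main} and let $\kappa$ be the number of cusps of $X$. Implied constants may depend on $\Gamma$, but never on $m\geq 1$.

Write $[u,w]$ for the determinant of $u,w\in\C^2$. By means of $u\mapsto[u,\cdot]$ we identify $V(m)$ with the homogeneous polynomials of degree $m$ in $w=(x,y)$, the action being $(\gamma P)(w)=P(\gamma^{-1}w)$. Then $\Lambda(m)$ consists of the polynomials with coefficients in $\so$. There is an invariant bilinear form on $V(m)$ with
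\begin{equation}\label{pairing}
\langle P,[u,\cdot]^m\rangle=P(u).
\end{equation}
The $\so$-dual $\check\Lambda(m)$ of $\Lambda(m)$ has the basis $e_k:=\binom mk x^ky^{m-k}$, $0\le k\le m$. It is also the $\Z$-dual of $\Lambda(m)$ for the form $\Imag\langle\cdot,\cdot\rangle/\Imag\tau$, where $\so=\Z+\Z\tau$.

We regard a cusp $a\in\PP^1(F)$ as a line in $\C^2$. Let $u_a$ be a shortest non-zero vector of $\so^2$ on this line, and put $\ell_a:=[u_a,\cdot]$. As the stabilizer $\Gamma_a$ is unipotent, we can arrange that $u_{\gamma a}=\gamma u_a$ for $\gamma\in\Gamma$. We use reduction theory in the following form, see \cite[section 3]{EP}. \emph{There is a locally finite, $\Gamma$-invariant, face-to-face tessellation of $\HH^3$ by convex ideal polyhedra, finite modulo $\Gamma$ and with vertex set $\PP^1(F)$, such that for each polyhedron $T$ some positive definite Hermitian form $Q_T$ on $\C^2$ satisfies}
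\begin{equation}\label{perfect}
Q_T(u_a)\geq 1\ \text{ for all } a\in\PP^1(F),\qquad Q_T(u_a)=1\ \text{ for the vertices $a$ of $T$}.
\end{equation}
The cells are the cusps, edges, faces and polyhedra, and $a\in\sigma$ means that $a$ is a vertex of $\sigma$. The stabilizer of a cell of positive dimension is finite, hence trivial. Let $\Sigma$ be a set of representatives for the orbits of these cells.

For a $\Gamma$-module $M$, the equivariant cochains on the cells of positive dimension form a complex
\[
C^1(M)\xrightarrow{\ d^1\ }C^2(M)\xrightarrow{\ d^2\ }C^3(M),\qquad C^i(M)\cong\bigoplus_{\sigma\in\Sigma,\ \dim\sigma=i}M.
\]
We have $C^{3-i}(M)=S_i\otimes_\Gamma M$, where $S_i$ is the group of finitely supported integral cochains on the cells of dimension $3-i$. The complex $S_2\to S_1\to S_0$ computes $H^*_c(\HH^3;\Z)$, so it is a finite free resolution of $\Z$. Thus $C^*(M)$ has cohomology $H_i(\Gamma;M)$ in degree $3-i$. Since $X$ is the interior of a compact $3$-manifold bounded by tori, we also get
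\begin{equation}\label{euler}
\sum_{\sigma\in\Sigma}\varepsilon_\sigma=\chi(X)=0,\qquad\text{where }\varepsilon_\sigma:=(-1)^{\dim\sigma+1}.
\end{equation}
We abbreviate $H_i:=H_i(\Gamma;\check\Lambda(m))$. The universal coefficient theorem gives
\begin{equation}\label{UC}
|H^{i+1}(\Gamma;\Lambda(m))_{\tors}|=|(H_i)_{\tors}|.
\end{equation}
Hence \eqref{mainH1} follows from the next lemma, for which we argue as in \cite{PR}.

\begin{lem}\label{LemH0}
The group $H_0$ is finite and $\log|H_0|=O(m\log m)$.
\end{lem}

\begin{proof}
For some $n\geq1$ there are $\gamma,\gamma'\in\Gamma$ which act by the substitutions $x\mapsto x+ny$ and $y\mapsto y+nx$. For $1\le k\le m$, the vector $(\gamma-1)e_k$ is $n(m-k+1)e_{k-1}$ plus terms of lower index, and $(\gamma'-1)e_{m-1}=nm\,e_m$. These vectors vanish in $H_0$ and span an $\so$-submodule of index $(n^{m+1}m\cdot m!)^2$.
\end{proof}

Suppose now that a Hermitian norm $\|\cdot\|_\sigma$ on $V(m)$ is given for each $\sigma\in\Sigma$, and give $C^i(V(m))$ the orthogonal sum of these norms. Let $\covol_\sigma$ be the covolume of $\check\Lambda(m)$ for $\|\cdot\|_\sigma$. Let the regulator $R_i$ be the covolume of the free part of $H_i$ for the subquotient norm, and let $\detp$ denote the product of the non-zero singular values of a real linear map. Then
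\begin{equation}\label{product}
|(H_1)_{\tors}|=|H_0|\cdot\frac{R_1}{R_2}\cdot\frac{\detp d^1}{\detp d^2}\cdot\prod_{\sigma\in\Sigma}\covol_\sigma^{\,\varepsilon_\sigma}.
\end{equation}
This is standard, see \cite[section 2.2]{BV}: if $v_i$ is the covolume of $C^i(\check\Lambda(m))$, then the lattice of integral $2$-cocycles has covolume $v_1R_1\detp d^1/(R_2|(H_1)_{\tors}|)$ when computed through $d^1$, and $v_2\detp d^2/(v_3|H_0|)$ when computed through $d^2$.

\section{The covolumes and the hyperbolic volume}\label{covolumes}

For a cell $\sigma$ of positive dimension, $|w|_\sigma:=\max_{a\in\sigma}|\ell_a(w)|$ is a norm on $\C^2$ with open unit ball $K_\sigma$. In this section we choose the norms in \eqref{product} and find the main term.

\begin{prop}\label{PropCovol}
There are Hermitian norms $\|\cdot\|_\sigma$, $\sigma\in\Sigma$, on the spaces $V(m)$ such that
\begin{equation}\label{supnorm}
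\|P\|_\sigma=e^{o(m)}\sup\nolimits_{K_\sigma}|P|
\end{equation}
uniformly in $P\in V(m)$, and
\[
\sum_{\sigma\in\Sigma}\varepsilon_\sigma\log\covol_\sigma=\frac{\vol(X)}{2\pi}\,m^2+o(m^2).
\]
\end{prop}

\subsection{The arcs attached to a cell}

We write $z,z'\in\PP^1(\C)$ for the classes of non-zero vectors $w,w'$. For $a\in\sigma$ let $B_a$ be the set of $z$ with $|\ell_a(w)|=|w|_\sigma$; note that $a\notin B_a$. A \emph{side} of $\sigma$ is a two-dimensional cell $f\subseteq\sigma$ together with a half-space which contains $\sigma$ and is bounded by the plane of $f$. So a polyhedron has one side for each face, a face has two sides, and an edge has none.

Choose a polyhedron $T\supseteq\sigma$, and use the Klein ball in coordinates where $Q_T$ is the standard form. By \eqref{perfect}, for $a\in\sigma$ the number $|\ell_a(w)|^2$ is equal to $1-a\cdot z$ up to a factor independent of $a$, where the dot is the scalar product on the unit sphere. Hence the $B_a$ form the inner normal fan of the Euclidean polytope $\sigma$. Their boundaries consist of great circle arcs $A_e=B_a\cap B_b$, one for each edge $e=(a,b)$ of $\sigma$. If $\sigma=e$ this arc is a full circle. Otherwise its ends are the inner unit normals $z_s$ of the two sides $s$ through $e$. The point $z_s$ depends on $s$ alone, not on $\sigma$: it is the only point at infinity of the half-space at which the $|\ell_a|$, $a\in f$, all agree. Let $p_s$ be the volume of the ideal pyramid with base $f$ and apex $z_s$.

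For $e=(a,b)$ we use the coordinate $\zeta=\ell_b/\ell_a$, up to a rotation, and put $\theta=\arg\zeta$. Then $a=\infty$, $b=0$, and $A_e$ lies on the unit circle. We orient it by increasing $\theta$, that is, as a part of $\partial B_a$. If a face $f\supset e$ lies over the positive real axis, then $|\ell_c/\ell_a|$ is proportional to $|\zeta-c|$, with $c>0$, for its other vertices $c$. So the arc of $f$ has the form $|\theta|\le\beta_f$ with $0<\beta_f<\pi$. Suppose that a polyhedron $T$ has dihedral angle $\phi_T$ at $e$ and lies in the sector $0\le\theta\le\phi_T$ between $f$ and $f'$. Its arc is contained in that of $f$ and has the ends $e^{i(\phi_T-\beta_{f'})}$ and $e^{i\beta_f}$, so it is $\phi_T-\beta_{f'}\le\theta\le\beta_f$. The angles $\theta_{e,\sigma}:=\int_{A_e}d\theta$ are therefore
\begin{equation}\label{angles}
\theta_{e,e}=2\pi,\qquad\theta_{e,f}=2\beta_f,\qquad\theta_{e,T}=\beta_f+\beta_{f'}-\phi_T.
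\end{equation}

Let $\mu$ be the measure $d\theta/2\pi$ on the union of the arcs of $\sigma$. Put $\lambda_e:=\log|[u_a,u_b]|$ and
\[
\delta(z,z'):=\frac{|[w,w']|}{|w|_\sigma|w'|_\sigma},\qquad
E_\sigma:=\frac1{2\pi}\Bigl(\vol(\sigma)-\sum_sp_s-\sum_e\theta_{e,\sigma}\lambda_e\Bigr).
\]
Here the sums are over the sides and the edges of $\sigma$, and $\vol(\sigma)=0$ if $\dim\sigma<3$. The function $\delta$ is comparable to the spherical distance.

\begin{lem}\label{LemPot}
The measure $\mu$ has mass one, and $\int\log\delta(z,z')\,d\mu(z)=E_\sigma$ for all $z'$.
\end{lem}

\begin{proof}
We recall the following from \cite[Chapter I]{Za}. The signed volume $v(z_0,z_1,z_2,z_3)$ of an ideal tetrahedron is an alternating, M\"obius invariant cocycle. The Bloch--Wigner function $\BW(\xi)=v(\infty,0,1,\xi)$ is positive for $\Imag\xi>0$ and satisfies
\[
d\BW(\xi)=\log|\xi|\,d\arg(1-\xi)-\log|1-\xi|\,d\arg\xi.
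\]

The integral in the lemma is continuous in $z'$, so we may assume that $z'$ is not a vertex and lies on no arc. Normalize $|w|_\sigma=|w'|_\sigma=1$. The closed form $\omega_a:=d\arg([w,w']/\ell_a(w))$ in the variable $z$ is singular only at $z'$ and $a$. Hence
\begin{equation}\label{winding}
\int_{\partial B_a}\omega_a=2\pi\ \text{ if }z'\in B_a,\qquad\int_{\partial B_a}\omega_a=0\ \text{ otherwise}.
\end{equation}
On $A_e$ we have $d\theta=\omega_a-\omega_b$. Summing over $e$, we see that $\mu$ has mass one. Next put
\[
\xi:=\frac{\ell_b(w)\ell_a(w')}{\ell_a(w)\ell_b(w')},\qquad\text{so that}\qquad1-\xi=\frac{[u_a,u_b][w,w']}{\ell_a(w)\ell_b(w')},\qquad\BW(\xi)=v(a,b,z',z).
\]
Since $|\ell_a(w)|=|\ell_b(w)|=1$ on $A_e$, the formula for $d\BW$ becomes
\[
\log\delta(z,z')\,d\theta=\log|\ell_a(w')|\,\omega_a-\log|\ell_b(w')|\,\omega_b-\lambda_e\,d\theta-d\BW(\xi).
\]
Integrate this over $A_e$ and sum over $e$. The first two terms give $\sum_a\log|\ell_a(w')|\int_{\partial B_a}\omega_a$. This vanishes by \eqref{winding}, because $|\ell_a(w')|=1$ if $z'\in B_a$. The third term gives $-\sum_e\theta_{e,\sigma}\lambda_e$.

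For the last term, orient each side $s$ so that the signed volume $v(s,z)$ of the pyramid over it is positive when $z$ lies at infinity of its half-space. By the description preceding \eqref{angles}, the arc of $(a,b)$ runs from $z_{s'}$ to $z_s$, where $\partial s$ contains the oriented edge $(a,b)$ and $\partial s'$ contains $(b,a)$. Using the cocycle relation we obtain
\[
\sum_e\int_{A_e}d\BW(\xi)=\sum_s\sum_{(a,b)\subset\partial s}v(a,b,z',z_s)=\sum_s\bigl(v(s,z_s)-v(s,z')\bigr)=\sum_sp_s-\vol(\sigma).\qedhere
\]
\end{proof}

\subsection{The choice of norms}

\begin{proof}[Proof of Proposition \ref{PropCovol}]
Fix $\sigma\in\Sigma$. Cut each arc $A_e$ into $m\mu(A_e)+O(1)$ pieces of equal measure, $m+1$ pieces in all. Let $z_0,\dots,z_m$ be their midpoints, and lift them to vectors with $|w_j|_\sigma=1$. We claim that, uniformly in $i$ and $z$,
\begin{equation}\label{riemann}
\sum_{j\neq i}\log\delta(z,z_j)\le mE_\sigma+o(m),\qquad\sum_{j\neq i}\log\delta(z_i,z_j)=mE_\sigma+o(m).
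\end{equation}
Indeed, replace $\delta$ by $\max(\delta,\eta)$ for a small $\eta>0$. After division by $m$ the sums become Riemann sums of a continuous function, and by Lemma \ref{LemPot} they converge uniformly to $E_\sigma+O(\eta)$. This proves the inequality. The arcs meet only at their ends, and at non-zero angles, so the $k$-th nearest point $z_j$ to $z_i$ has $\delta(z_i,z_j)\ge k/Cm$ for a constant $C$. The replacement therefore changes the second sum by at most $\sum_{k\le C\eta m}\log(C\eta m/k)=O(\eta m)$, which proves the equality.

We define $\|P\|_\sigma^2:=\sum_i|P(w_i)|^2$. By \eqref{riemann}, the products in Lagrange's formula
\[
P(w)=\sum_iP(w_i)\prod_{j\neq i}\frac{[w,w_j]}{[w_i,w_j]}
\]
are bounded by $e^{o(m)}$ on $K_\sigma$. This gives \eqref{supnorm}. By Vandermonde's formula, $\covol_\sigma=c_m\prod_{i\neq j}|[w_i,w_j]|$ with $c_m$ independent of $\sigma$. Thus
\[
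\log\covol_\sigma=\log c_m+m^2E_\sigma+o(m^2).
\]

In the alternating sum the terms $\log c_m$ cancel by \eqref{euler}, and it remains to compute $2\pi\sum\varepsilon_\sigma E_\sigma$. The volumes of the polyhedra add up to $\vol(X)$. Every side belongs to exactly one face and one polyhedron, so the $p_s$ cancel. By \eqref{angles}, the coefficient of $-\lambda_e$ is
\[
2\pi-\sum_{f\supset e}2\beta_f+\sum_{T\supset e}(\beta_f+\beta_{f'}-\phi_T)=2\pi-\sum_{T\supset e}\phi_T=0.\qedhere
\]
\end{proof}

\begin{bmrk}
For $D=3$ the polyhedra are regular tetrahedra, of volume $v_0$ say, and $\lambda_e=0$, $p_s=v_0$. Then $2\pi E_\sigma$ is $0$, $-2v_0$, $-3v_0$ in dimensions $1$, $2$, $3$. There are twice as many faces as tetrahedra, so each tetrahedron contributes $4v_0-3v_0=v_0$.
\end{bmrk}

\section{Estimation of the determinants}\label{determinants}

From now on we use the norms of Proposition \ref{PropCovol}. For each orbit of cusps, consider the $0$-cochain which is $a\mapsto\ell_a^m$ on this orbit and zero elsewhere. The coboundaries of these $\kappa$ cochains lie in $C^1(\check\Lambda(m))$ and are killed by $d^1$. They are linearly independent, because $\ell_a^m$ and $\ell_b^m$ are so for $a\neq b$. Let $W(m)$ be their complex span.

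\begin{prop}\label{PropDet}
For large $m$, the kernel of $d^1$ on $C^1(V(m))$ is $W(m)$. All non-zero singular values of $d^1$ and $d^2$ are $e^{o(m)}$, uniformly. In particular $\log\detp d^i=o(m^2)$.
\end{prop}

The proof uses three lemmas. For $w\in\C^2$ let $Y_w$ be the complex formed by the cells $\sigma$, cusps included, such that $w\in K_\sigma$.

\begin{lem}\label{LemAcyclic}
The complex $Y_w$ has the homology of a point.
\end{lem}

\begin{proof}
Identify $\HH^3$ with the convex set of rays of positive definite Hermitian $2\times2$ matrices. A Hermitian form $Q$ on $\C^2$ is a linear function of such matrices, with $Q(uu^*)=Q(u)$. Realize each cell $\sigma$ as the convex hull of the $u_au_a^*$, $a\in\sigma$, and let $Y$ be the resulting CW complex. With its vertices removed, $Y$ projects homeomorphically onto $\HH^3$. The function $q:=\inf_TQ_T$ is concave and homogeneous, and it equals $1$ on $Y$ by \eqref{perfect}.

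Let $L$ be the form $u\mapsto|[u,w]|^2$ and let $U:=Y\cap\{L<1\}$. Then $Y_w$ is the union of the cells contained in $U$. Since $\so^2$ has rank $4$, the map $u\mapsto[u,w]$ cannot embed it discretely in $\C$; hence $U$ contains a vertex. The link of each vertex of $Y$ is a plane, so by excision the homology of $U$ does not change when the vertices are removed. What remains is the non-empty convex subset $\{L<q\}$ of $\HH^3$. Thus $U$ has the homology of a point.

As $Y_w$ is the increasing union of the $Y_{tw}$ for $t\downarrow1$, we may assume that $L\neq1$ at all vertices. Then each cell $\sigma$ of positive dimension which is not in $Y_w$ has an interior point with $L>1$. Radial projection from this point deforms $\sigma\cap U$ onto $\partial\sigma\cap U$. Doing this in order of decreasing dimension, we deform $U$ onto $Y_w$.
\end{proof}

Let $\Hol$ be the sheaf of holomorphic functions on $\C^2$. Fix $t>1$ and put
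\[
M_\sigma:=\Hol(K_\sigma)/\Hol(tK_\sigma),\qquad M^i:=\prod_{\dim\sigma=i}M_\sigma,
\]
where the product is over all cells of dimension $i$. These are $\Gamma$-modules of cochains.

\begin{lem}\label{LemExact}
The sequence $0\to M^0\to M^1\to M^2\to M^3\to0$ is exact.
\end{lem}

\begin{proof}
We follow the usual proof of Leray's theorem. Let $\Z_\sigma$ be the constant sheaf on $K_\sigma$, extended by zero. The sheaves $\bigoplus_{\dim\sigma=i}\Z_\sigma$ form a complex whose stalk at $w$ is the chain complex of $Y_w$. By Lemma \ref{LemAcyclic} it resolves the constant sheaf on $\C^2$. Cartan's Theorem B \cite[Chapter VII]{Ho} gives $H^k(K;\Hol)=0$ for $k>0$ and every convex open set $K\subseteq\C^2$. Since $\operatorname{Ext}^k(\Z_\sigma,\Hol)=H^k(K_\sigma;\Hol)$, applying $\operatorname{Hom}(\cdot,\Hol)$ yields an exact sequence
\[
0\to\Hol(\C^2)\to\prod_{\dim\sigma=0}\Hol(K_\sigma)\to\dots\to\prod_{\dim\sigma=3}\Hol(K_\sigma)\to0.
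\]
The same holds for the sets $tK_\sigma$, and we take the quotient of the two sequences.
\end{proof}

\begin{lem}\label{LemCusp}
Let $a$ be a cusp. Every element of $H^0(\Gamma_a;M_a)$ is represented by a function of $\ell_a$ alone, and $H^2(\Gamma_a;M_a)=0$.
\end{lem}

\begin{proof}
Take coordinates with $\ell_a=y$. Then $K_a=\C\times\{|y|<1\}$, and $\Gamma_a$ consists of the maps $(x,y)\mapsto(x+sy,y)$ with $s$ in a lattice. Let $\wp$ be the Weierstrass function of this lattice. Integrating around a period parallelogram centred at $0$, we have
\[
y\,\partial_xg(x,y)=\frac1{2\pi i}\oint g(x+sy,y)\,\wp(s)\,ds
\]
for $g\in\Hol(K_a)$. Pairing opposite sides gives $y\partial_x=I_1(\gamma_1-1)+I_2(\gamma_2-1)$, where $\gamma_1,\gamma_2$ generate $\Gamma_a$ and the integral operators $I_j$ commute with $\Gamma_a$ and preserve $\Hol(K_a)$ and $\Hol(tK_a)$.

If the class of $g$ is invariant, it follows that $y\partial_xg$ extends to $tK_a$. Then so do $\partial_xg$ and $g-g(0,y)$, which is the first claim. Next, $y\partial_x$ is surjective on $M_a$, because $g(x,0)$ is entire and $g-g(x,0)$ lies in $y\partial_x\Hol(K_a)$. So the coinvariants of $M_a$ vanish. As $\Gamma_a\cong\Z^2$, they are isomorphic to $H^2(\Gamma_a;M_a)$.
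\end{proof}

\begin{proof}[Proof of Proposition \ref{PropDet}]
If $\sigma\subset\sigma'$ then $K_{\sigma'}\subset K_\sigma$, and $K_{\gamma\sigma}=\gamma K_\sigma$. So \eqref{supnorm} gives $\|d^i\|\le e^{o(m)}$. It remains to show that for each $t>1$ and all large $m$,
\begin{equation}\label{gap}
\|d^1c\|\geq t^{-m}\|c\|\ \text{ for }c\perp W(m),\qquad\|(d^2)^*c\|\geq t^{-m}\|c\|\ \text{ for }c\in C^3(V(m)).
\end{equation}
The modules $M^1,M^2,M^3$ are coinduced, since $\Gamma$ acts freely on the corresponding cells. By Lemma \ref{LemExact} and Shapiro's lemma, the complex $(M^1)^\Gamma\to(M^2)^\Gamma\to(M^3)^\Gamma$ computes $H^*(\Gamma;M^0)=\bigoplus_aH^*(\Gamma_a;M_a)$, where $a$ runs over the cusps modulo $\Gamma$. By Lemma \ref{LemCusp} its second map is onto, and the kernel of its first map consists of coboundaries of equivariant cochains $a\mapsto h_a(\ell_a)$.

We now expand in homogeneous polynomials. By \eqref{supnorm}, a series $\sum P_m$ with $\|P_m\|_\sigma\le r^{-m}$ converges on $rK_\sigma$. Conversely, by Cauchy's estimate, the homogeneous parts of an element of $\Hol(rK_\sigma)$ satisfy $\|P_m\|_\sigma\le r^{-m}e^{o(m)}$.

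Suppose that the first inequality in \eqref{gap} fails for unit vectors $c_m$, for infinitely many $m$. Then $\sum c_m$ defines an element of $(M^1)^\Gamma$ with zero coboundary. Hence $c_m\in W(m)+c_m'$, where the components of $\sum c'_m$ are holomorphic on the sets $tK_e$. As $c_m\perp W(m)$, we get $1\le\|c_m'\|\to0$, a contradiction.

If the second inequality fails for infinitely many unit vectors $c_m$, we use the surjectivity to write $c_m=d^2b_m+c'_m$ with $\|b_m\|\le e^{o(m)}$ and $\|c_m'\|\to0$. Taking the inner product with $c_m$ gives $1\le t^{-m}\|b_m\|+\|c_m'\|\to0$, again a contradiction.
\end{proof}

\section{Eisenstein cocycles of small height}\label{cocycles}

Let $u_1,\dots,u_\kappa$ be the vectors $u_a$ for a set of representatives of the cusps modulo $\Gamma$. The aim of this section is the following result, which is the only place where the congruence condition is needed.

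\begin{prop}\label{PropCoc}
There are $\gamma_1,\dots,\gamma_\kappa\in\Gamma$ with $\gamma_ju_j=u_j$ and, for all large $m$, cocycles $c_1,\dots,c_\kappa\colon\Gamma\to\Lambda(m)$ such that:
\begin{itemize}
\item[(i)] for each fixed $\gamma\in\Gamma$, the coefficients of $c_i(\gamma)$ are bounded by $e^{O(m\log m)}$;
\item[(ii)] the matrix with entries $c_i(\gamma_j)(u_j)$ is invertible.
\end{itemize}
\end{prop}

\subsection{The construction}

Let $\alpha\colon\so/N\so\to\Z$, where $N\geq1$ is an integer, be a function of sum zero with $\alpha(0)=0$. By Abel's theorem there is an elliptic function $h$ with periods $N\so$ and divisor $N\alpha$. Put $Z_\alpha:=h'/(Nh)$. This function is additive in $\alpha$ and does not change if $N$ is replaced by a multiple. It is holomorphic at $0$, and its poles are simple, with residue $\alpha(r)$ at $r\in\so$.

Let $\varphi\colon\so^2\to\Z$ be periodic under a subgroup of finite index. We extend $\varphi$ by zero to $\C^2$, and likewise each $\alpha$ to $\C$. We say that $\varphi$ is \emph{adapted} to a cusp $a$ if it vanishes on the line $a$ and has mean zero on the lattice points of each parallel line. Suppose that $\varphi$ is adapted to two cusps $a\neq b$. In the coordinates $(\ell_a,\ell_b)$ it is a matrix indexed by $(\so/N\so)^2$, for some $N$. All rows and columns of this matrix have sum zero, and those of index $0$ vanish. Hence $\varphi=\sum_k\alpha_k(\ell_a)\beta_k(\ell_b)$ with finitely many $\alpha_k,\beta_k$ as above. We define
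\[
\Phi_{a,b}:=[u_a,u_b]\sum_kZ_{\alpha_k}(\ell_a)Z_{\beta_k}(\ell_b),\qquad\Phi_{a,a}:=0.
\]
By additivity, $\Phi_{a,b}$ depends only on $\varphi$, $a$ and $b$. It is meromorphic on $\C^2$, periodic under $N\so^2$ and holomorphic at $0$. We have $\Phi_{b,a}=-\Phi_{a,b}$, and $\gamma\Phi_{a,b}=\Phi_{\gamma a,\gamma b}$ if $\gamma\in\Gamma$ preserves $\varphi$.

\begin{lem}\label{LemThree}
If $\varphi$ is adapted to $a$, $b$ and $c$, then $\Phi_{a,b}+\Phi_{b,c}+\Phi_{c,a}$ is constant.
\end{lem}

\begin{proof}
We may assume that the cusps are distinct. The form
\[
\Phi_{a,b}\,dx\wedge dy=\sum_kZ_{\alpha_k}(\ell_a)\,d\ell_a\wedge Z_{\beta_k}(\ell_b)\,d\ell_b
\]
has simple poles along lines parallel to $a$ or $b$. Its residue on a line parallel to $a$ is $dh/(Nh)$, where $h$ is an elliptic function on this line whose divisor is the restriction of $N\varphi$. This does not depend on $b$, so it cancels the residue coming from $\Phi_{c,a}=-\Phi_{a,c}$. By symmetry the sum has no poles. Being periodic, it is constant.
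\end{proof}

\begin{lem}\label{LemPar}
Let $\varphi$ be adapted to $a$ and invariant under an element $\gamma\in\Gamma$ of the form $\gamma w=w+n[u,w]u$, where $n\geq1$ and $0\neq u\in\so^2$. For $m\geq2$ the coefficient of $z^m$ in $\Phi_{a,\gamma a}(zu)$ is
\[
-n(m+1)\sum_{\lambda\in F^*}\varphi(\lambda u)\lambda^{-m-2}.
\]
\end{lem}

\begin{proof}
If $u$ lies on $a$, both sides vanish. Otherwise $\nu:=\ell_a(u)=\ell_{\gamma a}(u)$ is non-zero and $[u_a,\gamma u_a]=-n\nu^2$. We have to expand the elliptic function
\[
G(z):=\Phi_{a,\gamma a}(zu)=-n\nu^2\sum_kZ_{\alpha_k}(\nu z)Z_{\beta_k}(\nu z).
\]
Consider a pole $\lambda$ and put $r=\nu\lambda$. The coefficient of $(z-\lambda)^{-2}$ is $-n\varphi(\lambda u)$. The residue is a multiple of the constant term at $r$ of $Z_\alpha+Z_\beta$, where $\alpha=\sum_k\beta_k(r)\alpha_k$ and $\beta=\sum_k\alpha_k(r)\beta_k$. In the coordinates $(\ell_a,\ell_{\gamma a})$ the map $\gamma^{-1}$ sends $(s,r)$ to $(r,2r-s)$, because $(\gamma^{-1}-1)^2=0$. So the invariance of $\varphi$ gives $\alpha(s)=\beta(2r-s)$, whence $Z_\alpha(s)=-Z_\beta(2r-s)$. Thus $Z_\alpha+Z_\beta$ is odd about $r$ and the residue vanishes. By Liouville's theorem $G'(z)-2n\sum_\lambda\varphi(\lambda u)(z-\lambda)^{-3}$ is constant, and we expand at $0$.
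\end{proof}

We call a power series in one or two variables \emph{tame} if its coefficients lie in a number field and there is an integer $q\ge 1$ with the following property: for each coefficient $c$ of total degree $k$, the number $q^{k+1}k!\,c$ is an algebraic integer and all conjugates of $c$ have modulus at most $q^{k+1}$. Tameness is preserved by sums, products and linear substitutions with coefficients in $\so$. In particular the tame series in $x,y$, taken modulo constants, form a $\Gamma$-module $\mathcal T$.

Since $j(\so)$ is algebraic \cite[Proposition II.2.1]{Si}, we can fix $\Omega\in\C^*$ such that the lattice $\Omega\so$ has algebraic invariants $g_2,g_3$.

\begin{lem}\label{LemTame}
The Taylor series at $0$ of $\Omega^{-2}\Phi_{a,b}(w/\Omega)$ is tame.
\end{lem}

\begin{proof}
It suffices to treat $Z(z):=\Omega^{-1}Z_\alpha(z/\Omega)$. Let $\wp$ and $g_2$ belong to the lattice $N\Omega\so$. The corresponding elliptic curve and its torsion points are defined over $\overline\Q$. As $NZ$ is the logarithmic derivative of a function whose divisor consists of torsion points, $Z$ lies in $\overline\Q(\wp,\wp')$, and $Z(0)$ is algebraic. Moreover
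\[
Z'(z)=-\sum_{0\neq r\in\so/N\so}\alpha(r)\,\wp(z-\Omega r),
\]
and $\wp,\wp'$ take algebraic values at the points $-\Omega r$. Finally, $\wp''=6\wp^2-g_2/2$ shows by induction that $\wp^{(k)}$ is a polynomial of degree at most $k+1$ in $\wp$, $\wp'$ and $g_2/2$, with integer coefficients whose absolute values add up to at most $7^kk!$.
\end{proof}

\subsection{Separating the cusps}

\begin{proof}[Proof of Proposition \ref{PropCoc}]
The vectors $\lambda u_j\in\so^2$ with $|\lambda|=1$ are finite in number. They are pairwise inequivalent under $\Gamma$, since the cusp stabilizers are unipotent. They remain inequivalent modulo $n\so^2$ when $n$ is sufficiently divisible. To see this, write $\Gamma=\SL_2(F)\cap U$ with $U$ a compact open subgroup of $\SL_2(\widehat\so)$, and suppose that two of the vectors, $u$ and $u'$, are equivalent modulo every $n$. By compactness some $g\in U$ satisfies $gu=u'$. This equation defines an affine line over $F$ in $\SL_2$, and $F$ is dense in its finite adeles. So there is a solution in $\Gamma$, and $u=u'$.

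For each $i$ choose $u_i'\in2\so^2$ not proportional to $u_i$, and let $a_i$ be the line through $u_i-u_i'$. Then $\ell_{a_i}(u_i)=\ell_{a_i}(u'_i)\neq0$. Fix an even $n$ as above which divides none of these numbers and satisfies $\Gamma(n)\subset\Gamma$. Let $\varphi_i$ be the characteristic function of $u_i+n\so^2$ minus that of $u'_i+n\so^2$. It is invariant under $\Gamma(n)$ and adapted to $a_i$. By Lemmas \ref{LemThree} and \ref{LemTame}, applied to $\varphi_i$, the map
\[
\gamma\mapsto\Omega^{-2}\Phi_{a_i,\gamma a_i}(w/\Omega)
\]
is a cocycle $\Gamma(n)\to\mathcal T$. Let $\Theta_i\colon\Gamma\to\mathcal T$ be a cocycle representing its corestriction, and let $\Theta_{i,m}\colon\Gamma\to V(m)$ be the part of degree $m$.

Define $\gamma_j\in\Gamma(n)$ by $\gamma_jw=w+n[u_j,w]u_j$. On the normal subgroup $\Gamma(n)$, the cocycle $\Theta_i$ is cohomologous to the sum of the conjugates of the original cocycle under $\Gamma/\Gamma(n)$. The value of a coboundary at $\gamma_j$ vanishes on the line through $u_j$. So Lemma \ref{LemPar} gives
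\[
\Theta_{i,m}(\gamma_j)(u_j)=-n(m+1)\,\Omega^{-m-2}\sum_{g\in\Gamma/\Gamma(n)}\ \sum_{\lambda\in F^*}\varphi_i(\lambda gu_j)\lambda^{-m-2}.
\]
Only terms with $|\lambda|\geq1$ occur, and those with $|\lambda|>1$ contribute $o(1)$ to the double sum as $m\to\infty$. If $|\lambda|=1$, then $\lambda gu_j$ is too short to lie in $2\so^2$, which contains $u_i'+n\so^2$. By the choice of $n$ it can lie in $u_i+n\so^2$ only if $i=j$ and $\lambda=1$, and then it does so for $g=1$. Hence the matrix of double sums tends to a diagonal matrix with positive diagonal entries, and the $\Theta_{i,m}$ satisfy (ii) for large $m$.

It remains to make the cocycles integral. As $\Gamma$ is finitely generated, there are a number field $F'\supset F$ and an integer $q$, both independent of $m$, such that all values of $q^{m+1}m!\,\Theta_{i,m}$ have coefficients in $\so_{F'}$. Let $\eta$ run through a basis of $F'/F$ contained in $\so_{F'}$. The cocycles $\Tr_{F'/F}(\eta\,q^{m+1}m!\,\Theta_{i,m})$ take values in $\Lambda(m)$, and they satisfy (i) by tameness. Their complex span contains the $\Theta_{i,m}$, so $\kappa$ of them satisfy (ii).
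\end{proof}

\section{Bounding the regulators}\label{regulators}

\begin{prop}\label{PropReg}
One has $\log R_i=O(m\log m)$ for $i=1,2$, as $m\to\infty$.
\end{prop}

\begin{proof}
For large $m$ the group $H_2$ has rank $2\kappa$ by Proposition \ref{PropDet}. So has $H_1$, by \eqref{euler} and Lemma \ref{LemH0}. Call a vector or a linear form \emph{small} if its norm is at most $e^{O(m\log m)}$. If a lattice of rank $2\kappa$ and its dual each contain $2\kappa$ independent small vectors, then Hadamard's inequality bounds the covolume and its inverse by $e^{O(m\log m)}$. It therefore suffices to find $\kappa$ small classes in $H_i$ and $\kappa$ small $\so$-linear forms $H_i\to\so$, each family being independent over $\C$. (To pass to $\Z$, multiply by $1$ and $\tau$, and compose the forms with $\Imag(\cdot)/\Imag\tau$.) By \eqref{supnorm}, the norm of a cochain agrees up to a factor $e^{O(m)}$ with the largest modulus of its coordinates in the bases $(e_k)$.

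For $H_2$ we take the $\kappa$ generators of $W(m)$, and $\kappa$ coordinates on $C^1(\check\Lambda(m))$ which are independent on $W(m)$.

For $H_1$ we take the classes of the $1$-cycles $[\gamma_j]\otimes[u_j,\cdot]^m$ of the bar complex, and the linear forms defined by the cocycles $c_i$ of Proposition \ref{PropCoc}. By \eqref{pairing} the matrix of their pairings is $(c_i(\gamma_j)(u_j))$, so both families are independent. To see that they are small, fix chain equivalences in both directions between $S_*$ and the bar resolution. These are defined over $\Z[\Gamma]$ and do not depend on $m$. The components of the resulting elements of $C^2(\check\Lambda(m))$ and of its dual are thus fixed finite $\Z[\Gamma]$-linear combinations of the $[u_j,\cdot]^m$, respectively of values $c_i(\gamma)$. A fixed element of $\Gamma$ acts on $V(m)$ with norm $e^{O(m)}$, so Proposition \ref{PropCoc}(i) finishes the proof.
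\end{proof}

\subsection*{Conclusion}

We take logarithms in \eqref{product}. The factor $|H_0|$ and the regulators contribute $O(m\log m)$ by Lemma \ref{LemH0} and Proposition \ref{PropReg}. The determinants contribute $o(m^2)$ by Proposition \ref{PropDet}. With \eqref{UC} and Proposition \ref{PropCovol} we obtain
\[
\log|H^2(\Gamma;\Lambda(m))_{\tors}|=\frac{\vol(X)}{2\pi}\,m^2+o(m^2).
\]
This is \eqref{mainH2}. Since \eqref{mainH1} was shown in section \ref{voronoi}, Theorem \ref{Main} is proved. \qed

\end{document}
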